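\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem*{gLLL}{General LLL}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Deterministic Local Computation for the General Lov\'asz Local Lemma\\ with Probe Complexity Polynomial in the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Local Computation Algorithm (LCA) reveals a solution of a large instance one variable at a time, reading only a small part of the instance for each. We give a deterministic LCA for constraint satisfaction problems that satisfy the general, asymmetric condition of the Lov\'asz Local Lemma (LLL). Suppose there are $n$ variables, each constraint has at most $k$ variables, each variable lies in at most $d$ constraints, and the condition holds with slack $\epsilon$. Then every query is answered with $\poly(k,d,1/\epsilon,\log n)$ probes, for any number and order of queries. The algorithm of Achlioptas, Gouleakis and Iliopoulos~\cite{AGI} is randomized, has a bound of $n^{\beta}$ probes, and supports all $n$ queries only when the condition holds with a factor $kd$ to spare. Since our bound is polynomial in $1/\epsilon$, it covers the classical condition $\ee p(\Delta+1)\le 1$ with no added slack, and $k$-SAT up to the asymptotically tight threshold of Gebauer, Szab\'o and Tardos. As in~\cite{AGI,RTVX}, the algorithm keeps state between queries. Our bound is on probes, not on running time.
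\end{abstract}

\section{Introduction}

The Lov\'asz Local Lemma (LLL)~\cite{EL} guarantees that a family of constraints can be satisfied simultaneously, provided a random assignment is unlikely to violate each one, relative to the number and probability of the constraints it overlaps. The first algorithms for finding such an assignment, due to Beck~\cite{Beck} and Alon~\cite{Alon}, needed a much stronger hypothesis than the lemma. Moser and Tardos~\cite{MT} closed this gap for constraints on independent variables.

A \emph{Local Computation Algorithm} (LCA)~\cite{RTVX} is asked for the values of variables one after another. It must give each answer after probing a small part of the input, and all its answers must agree with a single solution. The hypothesis of the LLL is local, so it is natural to hope that its solutions can be accessed in this way. Rubinfeld, Tamir, Vardi and Xie~\cite{RTVX} showed that they can under hypotheses like those of Beck and Alon, and asked about the hypothesis of the lemma itself.

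The main obstacle is the degree. Near the LLL threshold, the effect of a random choice decays by only a constant factor per step in the dependency graph, while the number of constraints within reach grows by a factor as large as the degree. An algorithm that reads a ball around the queried variable therefore pays a great deal for little protection. To get a bound polynomial in the degree, it must decide which few constraints are worth reading.

Our algorithm does not read balls and does not resample. It maintains a certificate that the constraints it has examined remain satisfiable, with room reserved for their unexamined neighbors. To answer a query it moves the distribution of the queried variable to a point mass in small steps. Before each step it examines just one more constraint, the one whose reservation is most at risk. Our key observation is that the certificate can be kept in a state where the effect of a step on all the reservations is small in Euclidean norm. This costs each constraint only a fraction of its slack, however many queries are made.

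\subsection{Related work in local computation algorithms}

The LCAs of~\cite{RTVX} for $k$-SAT and hypergraph $2$-coloring keep state between queries, and Alon, Rubinfeld, Vardi and Xie~\cite{ARVX} made them space-efficient. Both papers lose a constant factor in the exponent of the LLL condition. For $k$-uniform hypergraphs in which each edge meets at most $\Delta$ others, Dorobisz and Kozik~\cite{DK} achieve polylogarithmic time with linear memory when $2\ee(\Delta+1)<2^{\alpha k}$, for $\alpha<1/3$ and large $k$. The LLL corresponds to $\alpha=1$.

The work closest to ours is that of Achlioptas, Gouleakis and Iliopoulos~\cite{AGI}, who run the Moser--Tardos algorithm in a ball around each query. For polylogarithmic $k,d$ and bounded LLL weights, they answer $n^\alpha$ queries in time $n^\beta$ each, with error probability $n^{-\gamma}$, provided
\[
\beta\,\frac{\log(1/(1-\epsilon))}{\log(kd)}>\alpha+\gamma \enspace .
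\]
To answer all $n$ queries with $\beta<1$, this requires $1-\epsilon<1/(kd)$.

A second line of work measures probes, as we do, but forbids state. It assumes a \emph{polynomial criterion} of the form $p\le \Delta^{-c}$, where $p$ bounds the probabilities of the bad events, $\Delta$ is the dependency degree and $c$ is a large constant. Brandt, Grunau and Rozho\v{n}~\cite{BGR} showed that the randomized complexity is then $\Theta(\log n)$ for constant $\Delta$. Davies-Peck~\cite{DP} obtained $\Delta^{O(\log\log_{1/p}n)}$ probes for general $\Delta$, and lists the asymmetric condition, tighter criteria and derandomization as open directions. The $\poly(\log\log n)$-round distributed algorithm of Flin et al.~\cite{FGHMN} also assumes a polynomial criterion.

Several of our ingredients come from outside this literature. The certificate is built on the independence polynomial, whose role in the LLL was found by Shearer~\cite{Shearer} and developed in~\cite{SS,KS}. Harvey, Srivastava and Vondr\'ak~\cite{HSV} used its multilinearity to round variables one at a time, in an algorithm that reads the whole instance. Rounding in small steps, and choosing signs by a potential function, are standard in discrepancy theory~\cite{Spencer,Raghavan,Bansal}. Always serving the constraint most at risk is the greedy strategy of the cup game~\cite{DS}. To our knowledge, the new ingredients are a certificate that can grow as the instance is read (Lemma~\ref{lem:admit}) and a way to bound its sensitivity at a cost charged to each constraint separately (Lemma~\ref{lem:cool}).

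\subsection{Our contributions}

We consider $n$ independent variables and constraints on at most $k$ variables each, with every variable in at most $d$ constraints. The LLL condition has $\epsilon$-slack if it holds with a factor $1-\epsilon$ to spare (see Section~\ref{sec:lll}).

\begin{theorem}[Informal Statement]
Instances satisfying the general LLL condition with $\epsilon$-slack have a deterministic LCA that makes $\poly(k,d,1/\epsilon,\log n)$ probes per query.
\end{theorem}

The polynomial is fixed, and $k$, $d$ and $\epsilon$ may depend on $n$ in any way. For the polylogarithmic $k,d$ considered in~\cite{AGI} and any $\epsilon\ge 1/\poly(\log n)$, the number of probes is polylogarithmic. There is no limit on the number of queries and no probability of error.

The theorem has two limitations. The algorithm keeps state, so it is incomparable with the stateless algorithms of~\cite{BGR,DP}. It also evaluates the independence polynomial of the constraints it has read, which may take exponential time. Thus we answer the question of~\cite{RTVX} for probe complexity, and leave open whether the same bound holds for running time.

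We give three applications. None of them assumes any slack.

\subsubsection{$k$-SAT}

Gebauer, Szab\'o and Tardos~\cite{GST} proved that a $k$-CNF formula is satisfiable if each variable occurs in at most $2^{k+1}/(\ee(k+1))$ clauses. They also constructed unsatisfiable formulas that exceed this bound by a factor of only $1+o(1)$ as $k\to\infty$.

\begin{theorem}\label{thm:sat}
For $k$-CNF formulas on $n$ variables, each occurring in at most $d\le 2^{k+1}/(\ee(k+1))$ clauses, a deterministic LCA finds a satisfying assignment with $\poly(k,d,\log n)$ probes per query.
\end{theorem}

\subsubsection{The Symmetric Condition}

\begin{theorem}\label{thm:sym}
Suppose each constraint has at most $k$ variables, is violated with probability at most $p$, and shares variables with at most $\Delta$ others, where $\Delta\ge1$. If $\ee p(\Delta+1)\le1$, then a deterministic LCA finds a solution with $\poly(k,\Delta,\log n)$ probes per query.
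\end{theorem}

This includes the $2$-coloring of $k$-uniform hypergraphs whenever $2\ee(\Delta+1)\le 2^k$.

\subsubsection{Non-Uniform Hypergraph Coloring}

The condition below is from~\cite{MR}. It was treated in~\cite{AGI}, with added slack, for bounded degrees and edge sizes and polylogarithmically many queries.

\begin{theorem}\label{thm:hyp}
Consider hypergraphs on $n$ vertices with maximum degree $d$ and edge sizes between $3$ and $k$, in which each vertex lies in at most $\Delta_r$ edges of size $r$. If $\sum_r\Delta_r2^{-r/2}\le 1/(6\sqrt2)$, then a deterministic LCA finds a proper $2$-coloring with $\poly(k,d,\log n)$ probes per query.
\end{theorem}

\section{Background}

\subsection{The Lov\'asz Local Lemma}\label{sec:lll}

For a graph $G$ on $[m]$, let $N(i)$ be the set of neighbors of $i$, let $N[i]=N(i)\cup\{i\}$, and let $N[I]=\bigcup_{i\in I}N[i]$. We write $V+i$ for $V\cup\{i\}$ and $V-i$ for $V\setminus\{i\}$.

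\begin{gLLL}
Let $A_1,\dots,A_m$ be events under a probability measure $\mu$, with each $A_i$ mutually independent of $\{A_j: j\notin N[i]\}$. If there are positive numbers $\psi_i$ with $\mu(A_i)\prod_{j\in N[i]}(1+\psi_j)\le\psi_i$ for all $i$, then with positive probability no $A_i$ occurs.
\end{gLLL}

\begin{definition}
For $0<\epsilon<1$, the LLL condition holds with \emph{$\epsilon$-slack} with respect to $G$ if there are positive numbers $\psi_i$ such that
\begin{equation}\label{eq:lll}
\mu(A_i)\prod_{j\in N[i]}(1+\psi_j)\le(1-\epsilon)\,\psi_i\qquad\text{for all } i\in[m]\enspace .
\end{equation}
\end{definition}

\subsection{Local Computation Algorithms}

An LCA receives a sequence of queries, each naming a variable, and must output a value for that variable before it sees the next query. It accesses the input only through \emph{probes}, and it may remember what it learned during earlier queries. A deterministic LCA is correct if, for every input and every query sequence, some solution agrees with all its answers. Its \emph{probe complexity} is the largest number of probes it makes on a single query.

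\subsection{The Independence Polynomial}

Let $U\subseteq[m]$ and $w\in[0,\infty)^U$. For $V\subseteq U$ define
\[
Z(V)=\sum_{\substack{I\subseteq V\\ I\text{ independent in }G}}(-1)^{|I|}\prod_{i\in I}w_i\enspace .
\]
We call $w$ \emph{feasible} if $Z(V)>0$ for all $V\subseteq U$. This is Shearer's condition~\cite{Shearer}. Taking $V=\{i\}$ shows that it implies $w_i<1$. For feasible $w$ and any $S\subseteq[m]$, put
\[
\Phi_V(S)=\frac{Z(V\setminus S)}{Z(V)}\enspace,\qquad \Phi(S)=\Phi_U(S)\enspace .
\]
Since $Z(V)=Z(V-i)-w_iZ(V\setminus N[i])$, for $i\in S\cap V$ we have
\begin{equation}\label{eq:rec}
\frac{Z(V)}{Z(V-i)}=1-w_i\Phi_{V-i}(N(i))\enspace,\qquad
\Phi_V(S)=\frac{\Phi_{V-i}(S)}{1-w_i\Phi_{V-i}(N(i))}\enspace .
\end{equation}
The following positivity property is standard~\cite{SS}.

\begin{lemma}\label{lem:pos}
Let $w$ be feasible. Then every vector in the box $[0,w]$ is feasible, and on a neighborhood of this box each $\Phi_V(S)$ is a convergent power series in the weights, with nonnegative coefficients and constant term $1$.
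\end{lemma}

\begin{proof}
Feasibility is an open condition, so some feasible $\bar w$ exceeds $w$ in every coordinate. We show by induction on $|V|$ that $Z(V)>0$ on $[0,\bar w]$ and that each $\Phi_V(S)$ has such an expansion there. For $i\in V$, the series $w_i\Phi_{V-i}(N(i))$ has nonnegative coefficients by induction. By~\eqref{eq:rec} it is less than $1$ at $\bar w$, and hence on the whole box. So $Z(V)>0$ on the box, and the denominator in~\eqref{eq:rec} can be expanded as a geometric series. If $S\cap V=\emptyset$, then $\Phi_V(S)=1$.
\end{proof}

The series $\Phi_V(S)$ is obtained from $\Phi(S)$ by setting the weights outside $V$ to zero. Therefore $\Phi_V(S)$ and all its derivatives are nondecreasing in both $w$ and $V$. We refer to this as \emph{monotonicity}. Removing the elements of $S\subseteq U$ one at a time, it gives
\begin{equation}\label{eq:submult}
1\le\Phi(S)\le\prod_{i\in S}\Phi(\{i\})\enspace .
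\end{equation}

Write $\partial_i=w_i\,\partial/\partial w_i$. The \emph{heat} of $i\in U$ and the \emph{influence matrix} $H$ are
\[
h_i=-\partial_i\ln Z(U)=w_i\Phi(N[i])=\Phi(\{i\})-1\enspace,\qquad H_{ij}=\partial_jh_i\enspace .
\]
The matrix $H$ is symmetric because the operators $\partial_i$ commute, and it is entrywise nonnegative by Lemma~\ref{lem:pos}. Hence its operator norm $\|H\|$ is an eigenvalue with a nonnegative eigenvector. Differentiating $h_i=w_iZ(U\setminus N[i])/Z(U)$ gives $H_{ii}=h_i+h_i^2$, so
\begin{equation}\label{eq:heat}
h_i\le\sqrt{\|H\|}\enspace .
\end{equation}

\section{Statement of Results}

\paragraph{The Setting.}
There are $n$ variables with finite domains, a product measure $\mu$, and $m$ constraints. Constraint $i$ depends on a nonempty set $\var(i)$ of at most $k\le n$ variables, and $A_i$ is the event that it is violated. The set $K(x)$ of constraints containing the variable $x$ has size at most $d$. In particular $m\le nd$.

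The \emph{dependency graph} joins two constraints when they share a variable. We allow certain edges to be left out, as in the lopsided LLL~\cite{ES}. A spanning subgraph $G$ of the dependency graph is \emph{admissible} if the following holds whenever distinct nonadjacent constraints $i,j$ share a variable $x$: the variable $x$ is Boolean, and the indicators of $A_i$ and $A_j$ are both nondecreasing or both nonincreasing in $x$. The dependency graph itself is always admissible. For a CNF formula, so is the graph joining clauses that contain opposite literals. Every admissible graph has maximum degree at most $kd$.

\paragraph{Assumptions.}
The algorithm knows $n$, $k$, $d$ and $\epsilon$. A probe to a variable $x$ returns its distribution and the list $K(x)$. A probe to a constraint $i$ returns $\var(i)$, its forbidden assignments and $\psi_i$. Whether two constraints are adjacent in $G$ is determined by their descriptions.

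\begin{theorem}\label{thm:main}
There is a deterministic LCA that is correct on every instance satisfying the LLL condition with $\epsilon$-slack with respect to an admissible graph, and has probe complexity
\[
O\!\left(k^3d^7\epsilon^{-6}\log^7\frac{2nd}{\epsilon}\right)\enspace .
\]
\end{theorem}

\begin{remark}
We have not optimized the exponents. The bound does not depend on the sizes of the domains or of the $\psi_i$. Between queries it is enough to remember the distinct past queries, in order, and the answers to past probes, since everything else can be recomputed.
\end{remark}

\section{Our Algorithm}

The algorithm uses the parameters
\[
P=\frac{6nd}{\epsilon},\qquad M=\left\lceil\frac{16\ln P}{\epsilon}\right\rceil,\qquad L=4M^2,\qquad \gamma=\frac1{8M^3kd^2},\qquad\theta=\frac{\epsilon}{16kd}\enspace .
\]
Note that $M\ge 16/\epsilon$ and $P^{1/M}\le \ee^{\epsilon/16}\le1+\epsilon/8$.

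\paragraph{The state.}
We maintain a product measure $\pi$, initially $\mu$, and a set $U$ of \emph{admitted} constraints, initially empty. Each $i\in U$ has two discount factors $a_i,b_i\in(0,1]$ and the weight
\begin{equation}\label{eq:w}
w_i=\Big(1+\frac\epsilon2\Big)\,a_i\,b_i\,\pi(A_i)\prod_{j\in N(i)\setminus U}(1+\psi_j)\enspace .
\end{equation}
Our certificate is the feasibility of $w$. The factor $1+\psi_j$ reserves room for a neighbor $j$ that has not been admitted. The \emph{pressure} on a constraint $j\notin U$ is
\[
\kappa_j=\frac{\Phi(N(j))}{\prod_{i\in N(j)\cap U}(1+\psi_i)}\enspace .
\]
We will see that the room reserved for $j$ suffices as long as $\kappa_j\le1+\epsilon/8$. The \emph{frontier} is the set of $j\notin U$ that have a neighbor in $U$. Every other $j\notin U$ has $\kappa_j=1$.

\paragraph{Two operations.}
\textsc{Admit}$(j)$ probes $j$, its variables and the constraints containing them, which takes at most $3kd$ probes. It then adds $j$ to $U$, with $a_j=b_j=1$. These probes suffice to compute all weights, the frontier and all pressures.

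\textsc{Cool} makes no probes. It chooses $y\in[0,1]^U$ maximizing $\sum_iy_i$ subject to
\begin{equation}\label{eq:cool}
h_i(w')+Ly_i\le h_i(w)\quad\text{for all }i\in U,\qquad\text{where }w'_l=(1-y_l)w_l\text{ for }l\in U\enspace,
\end{equation}
and multiplies each $a_i$ by $1-y_i$. The vectors satisfying~\eqref{eq:cool} form a compact set containing $0$, so a maximizer exists. Here and below, ties are broken by a fixed rule.

\paragraph{Answering a query.}
The marginal $\pi_x$ of the queried variable $x$ is rounded in \emph{phases}. A phase splits the support of $\pi_x$ into halves $X_0$ and $X_1$. It then changes $t=\pi_x(X_1)$ in \emph{rounds}, keeping the conditional distribution on each half fixed, until one half has almost all the mass. The direction of each change is chosen using the potential
\begin{equation}\label{eq:pot}
\Psi=\sum_{i\in U}\Phi(\{i\})\,a_i^{-M}\;+\;\sum_{j\notin U}\Big(\kappa_j^M+\frac4\epsilon\Big)\;+\;C\enspace .
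\end{equation}
The \emph{clock} $C$ is zero between phases. After $s$ rounds of a phase it is
\[
C=\frac{\Phi(K(x))}{\Phi_0}\,\sqrt{t(1-t)}\,\Big(1-\frac{\gamma^2}8\Big)^{-s}\enspace,
\]
where $\Phi_0$ is the value of $\Phi(K(x))$ at the start of the phase. Constraints outside $U$ and the frontier contribute constants to $\Psi$, so comparing the two directions takes no probes.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\Procedure{Answer}{$x$}
\State Probe $x$, and \textsc{Admit} the constraints of $K(x)\setminus U$ one by one
\State Replace $\pi_x$ by a distribution on at most $d+1$ values that preserves every $\pi(A_i)$\label{ln:cara}
\While{$\pi_x$ is not a point mass}\Comment{one phase}
\State Split the support of $\pi_x$ into $X_0,X_1$, with sizes differing by at most $1$
\State $t\gets\pi_x(X_1)$; \ $s\gets0$; \ $\Phi_0\gets\Phi(K(x))$
\While{$\theta<t<1-\theta$}\Comment{one round}
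\State If the frontier is nonempty, \textsc{Admit} a frontier constraint of maximum pressure\label{ln:admit}
\State \textsc{Cool}
\State $s\gets s+1$; \ $t\gets t\pm\gamma\,t(1-t)$, with the sign giving the smaller $\Psi$\label{ln:step}
\EndWhile
\State Condition $\pi_x$ on the heavier half, and multiply $b_i$ by $1-\theta$ for each $i\in K(x)$\label{ln:round}
\EndWhile
\State \Return the value on which $\pi_x$ is concentrated
\EndProcedure
\end{algorithmic}
\end{algorithm}

A repeated query receives its earlier answer. Line~\ref{ln:cara} is possible by Carath\'eodory's theorem: the vector $(\pi(A_i))_{i\in K(x)}$ has at most $d$ coordinates and is a convex combination of the corresponding vectors conditioned on the values of $x$.

The analysis shows that $\Psi$ never exceeds $P$, and each of its three parts then gives one guarantee. The first ensures that cooling uses only a fraction of each constraint's slack. The second ensures that any constraint can be admitted at any time. The third ensures that phases are short.

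To see why $\Psi$ stays small, imagine choosing the sign in Line~\ref{ln:step} with probability proportional to the resulting $Z(U)$, as in a Doob transform. Then no $\Phi(S)$ increases in expectation, so only the powers $\kappa_j^M$ can increase, and only at second order. After cooling, these second-order terms add up to at most the largest $\kappa_j^M$, and Line~\ref{ln:admit} has already removed that much.

\section{Proof of Theorem~\ref{thm:main}}

We first examine the three operations of a round and then combine them. Primes and the superscripts $\pm$ indicate quantities computed with the weights $w'$ and $w^\pm$.

\subsection{Admitting a Constraint}

The first lemma says that a constraint under low pressure is no more harmful than the room reserved for it.

\begin{lemma}\label{lem:admit}
Let $w$ be feasible on $U$ and let $j\notin U$. Define $w'$ on $U+j$ by $w'_i=w_i/(1+\psi_j)$ for $i\in N(j)\cap U$ and $w'_i=w_i$ for the other $i\in U$, with $w'_j\ge0$ satisfying
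\[
\rho:=w'_j\,\Phi(N(j))\le\frac{\psi_j}{1+\psi_j}\enspace .
\]
Then $w'$ is feasible, $\Phi'(\{j\})\le1/(1-\rho)$, and for every $S\subseteq U$,
\[
\Phi'(S)\le\Phi(S)\qquad\text{and}\qquad\Phi'(S+j)\le(1+\psi_j)\,\Phi(S)\enspace .
\]
\end{lemma}

\begin{proof}
Let $V,S\subseteq U$. Since $w'\le w$ on $U$, we have $Z'(V)>0$ and $\Phi'_V(S)\le\Phi_V(S)$. Monotonicity also gives $w'_j\Phi'_V(N(j))\le\rho<1$. By~\eqref{eq:rec}, $Z'(V+j)>0$, so $w'$ is feasible, and
\begin{equation}\label{eq:withj}
\Phi'_{V+j}(S+j)\le\frac{\Phi_V(S)}{1-\rho}\le(1+\psi_j)\,\Phi_V(S)\enspace .
\end{equation}
Taking $V=U$ proves the claims about $\Phi'(\{j\})$ and $\Phi'(S+j)$.

It remains to show that $\Phi'_{V+j}(S)\le\Phi_V(S)$ for all $S\subseteq U$, which we do by induction on $|V|$. If $S\cap V=\emptyset$, both sides equal $1$. Otherwise pick $i\in S\cap V$ and apply~\eqref{eq:rec} to both sides. The numerators satisfy $\Phi'_{V-i+j}(S)\le\Phi_{V-i}(S)$ by induction. For the denominators we need
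\[
w'_i\,\Phi'_{V-i+j}(N(i))\le w_i\,\Phi_{V-i}(N(i))\enspace .
\]
If $i$ is not adjacent to $j$, this is again the induction hypothesis. If $i$ is adjacent to $j$, it follows from~\eqref{eq:withj} and $w'_i=w_i/(1+\psi_j)$.
\end{proof}

\subsection{Bounding the Influence Matrix}

Condition~\eqref{eq:cool} lets a constraint give up slack only if its own heat falls by a much larger amount. The next lemma shows that such a trade is available whenever $\|H\|>L$.

\begin{lemma}\label{lem:cool}
Suppose $w$ is feasible and $\Phi(\{i\})\le4M$ for all $i\in U$. After \textsc{Cool}, the weights are feasible, $\|H\|\le L$, and no term of $\Psi$ has increased.
\end{lemma}

\begin{proof}
Let $y$ be the maximizer and $w'$ the new weights. These are feasible because $w'\le w$.

Suppose $\Lambda=\|H(w')\|>L$, and let $v\ge0$ be a nonzero vector with $H(w')v=\Lambda v$. For $z\ge0$ define $y(z)\in[0,1]^U$ by $1-y_i(z)=(1-y_i)\ee^{-zv_i}$. We claim that $y(z)$ satisfies~\eqref{eq:cool} for all small $z>0$. If $v_i>0$, the left side of the $i$-th inequality has derivative
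\[
-\Lambda v_i+L(1-y_i)v_i<0
\]
at $z=0$. If $v_i=0$, then $y_i(z)$ is constant and the heat of $i$ does not increase, by monotonicity. This proves the claim. Moreover, if $v_i>0$ then row $i$ of $H(w')$ is nonzero, so $w'_i>0$ and $y_i<1$. Hence $\sum_iy_i(z)>\sum_iy_i$, which contradicts the choice of $y$.

The pressures and the clock do not increase, by monotonicity. For $i\in U$, inequality~\eqref{eq:cool} gives $y_i\le h_i(w)/L<1$, so $a_i$ stays positive. Using $\Phi(\{i\})\le 4M=L/M$ and Bernoulli's inequality, it also gives
\[
\Phi'(\{i\})\le\Phi(\{i\})-Ly_i\le\Phi(\{i\})(1-My_i)\le\Phi(\{i\})(1-y_i)^M\enspace .
\]
So $\Phi(\{i\})a_i^{-M}$ does not increase.
\end{proof}

\subsection{Changing a Marginal}

The two choices in Line~\ref{ln:step} multiply the mass of $X_1$ by $1\pm\gamma(1-t)$ and the mass of $X_0$ by $1\mp\gamma t$. Each $\pi(A_i)$ is a nonnegative linear function of these two masses. Hence, writing $K=K(x)\subseteq U$, the new weights are
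\[
w_i^\pm=(1\pm\sigma_i)\,w_i\ \text{ with }|\sigma_i|\le\gamma\quad(i\in K),\qquad w_i^\pm=w_i\quad(i\in U\setminus K)\enspace,
\]
where we take $\sigma_i=0$ if $w_i=0$. Since $G$ is admissible, $\sigma_i\sigma_j\ge0$ for nonadjacent $i,j\in K$.

\begin{lemma}\label{lem:step}
Suppose $w$ is feasible and $\|H\|\le L$, and let $u=H\mathbf 1_K$. Then $w^+$ and $w^-$ are feasible. Moreover, there is a distribution $(q_+,q_-)$ on the sign such that, for every $S\subseteq U$ and both signs,
\begin{enumerate}
\item[(a)] $q_+\Phi^+(S)+q_-\Phi^-(S)\le\Phi(S)$;
\item[(b)] $\Phi^\pm(S)\le\frac43\Phi(S)$;
\item[(c)] $q_\pm\Phi^\pm(K)\le\frac12\Phi(K)$;
\item[(d)] $|\Phi^\pm(S)/\Phi(S)-1|\le2\gamma\sum_{l\in S}u_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Throughout, $I$ ranges over the independent subsets of $K$, and $\sigma^I=\prod_{i\in I}\sigma_i$. (If $G$ is the dependency graph, then $K$ is a clique and $|I|\le1$.) For $V\subseteq U$ put
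\[
h_I(V)=\Phi_V(N[I])\prod_{i\in I}w_i\quad\text{if }I\subseteq V,\qquad h_I(V)=0\quad\text{otherwise}\enspace .
\]
Then $h_I(U)$ is a power series with nonnegative coefficients, and $h_I(V)$ is obtained from it by setting the weights outside $V$ to zero. Since $Z(V)$ is multilinear, its Taylor expansion at $w$ reads
\[
f_\pm(V):=\frac{Z^\pm(V)}{Z(V)}=\sum_I(\mp1)^{|I|}\,\sigma^I\,h_I(V)\enspace .
\]

For nonempty $I=\{i_1,\dots,i_r\}$ we have the telescoping product
\[
h_I(U)=\prod_{c=1}^r h_{\{i_c\}}\big(U\setminus N[\{i_1,\dots,i_{c-1}\}]\big)\enspace .
\]
By monotonicity and~\eqref{eq:heat}, the $c$-th factor is at most $h_{i_c}\le2M$, and applying $\partial_l$ to it gives at most $H_{i_cl}$. Therefore
\begin{equation}\label{eq:hI}
h_I(V)\le(2M)^{|I|}\qquad\text{and}\qquad\partial_lh_I(U)\le(2M)^{|I|-1}\sum_{i\in I}H_{il}\enspace .
\end{equation}
As $2M\gamma d\le1/8$, we have $(1+2M\gamma)^d\le\ee^{1/8}<8/7$. The first bound in~\eqref{eq:hI} thus gives $6/7\le f_\pm(V)\le8/7$ for every $V$. So $w^\pm$ is feasible, and (b) follows from
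\[
\Phi^\pm(S)=\Phi(S)\,\frac{f_\pm(U\setminus S)}{f_\pm(U)}\enspace .
\]

Let $\bar f(V)=\frac12(f_+(V)+f_-(V))=\sum_{|I|\text{ even}}\sigma^Ih_I(V)$. Pairing up the elements of $I$ shows that every term is nonnegative. Hence $1\le\bar f(V)\le\bar f(U)$. Define
\[
q_\pm=\frac{f_\pm(U)}{2\bar f(U)}\enspace .
\]
The left side of (a) equals $\Phi(S)\bar f(U\setminus S)/\bar f(U)$, which proves (a). Since $f_\pm(U\setminus K)=1$, the left side of (c) equals $\Phi(K)/(2\bar f(U))$, which proves (c).

For (d), note that $h_I(U)-h_I(U\setminus S)$ is the sum of those monomials of $h_I(U)$ that involve a weight from $S$. The operator $\sum_{l\in S}\partial_l$ multiplies each of them by a positive integer, so the difference lies between $0$ and $\sum_{l\in S}\partial_lh_I(U)$. By~\eqref{eq:hI},
\[
|f_\pm(U)-f_\pm(U\setminus S)|\le\sum_{I\neq\emptyset}\gamma^{|I|}(2M)^{|I|-1}\sum_{i\in I}\sum_{l\in S}H_{il}\le\gamma(1+2M\gamma)^{d-1}\sum_{l\in S}u_l\le\frac87\,\gamma\sum_{l\in S}u_l\enspace .
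\]
Dividing by $f_\pm(U)\ge6/7$ gives (d).
\end{proof}

\begin{lemma}\label{lem:move}
Suppose that before Line~\ref{ln:step} the weights are feasible, $\|H\|\le L$, and $\kappa_j^M\le B$ for every frontier constraint $j$, where $B\ge0$. Then Line~\ref{ln:step} increases $\Psi$ by at most $B$.
\end{lemma}

\begin{proof}
It suffices to bound the expected increase when the sign is drawn from $(q_+,q_-)$. By Lemma~\ref{lem:step}(a), the first sum in~\eqref{eq:pot} does not increase in expectation.

For the clock, let $g_\pm$ be the factor by which $\sqrt{t(1-t)}$ changes. Then $g_\pm^2=1-\beta\pm\alpha$, where $\alpha=\gamma(1-2t)$ and $\beta=\gamma^2t(1-t)$. Hence
\[
\Big(\frac{g_++g_-}2\Big)^2=\frac{1-\beta+\sqrt{(1-\beta)^2-\alpha^2}}2\le1-\beta-\frac{\alpha^2}4=1-\frac{\gamma^2}4\enspace,
\]
so $(g_++g_-)/2\le1-\gamma^2/8$. By Lemma~\ref{lem:step}(c), the expected new value of the clock is at most
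\[
C\cdot\frac{g_++g_-}2\cdot\Big(1-\frac{\gamma^2}8\Big)^{-1}\le C\enspace .
\]

It remains to consider the pressures, which change only on the frontier. There $\kappa_j$ is multiplied by a random factor $1+\xi_j$. By Lemma~\ref{lem:step}(a) and (d),
\[
\E[\xi_j]\le0\qquad\text{and}\qquad|\xi_j|\le\delta_j:=2\gamma\sum_{l\in N(j)\cap U}u_l\enspace .
\]
We have $\|u\|^2\le L^2d$, and $G$ has maximum degree at most $kd$. By the Cauchy--Schwarz inequality,
\[
\sum_j\delta_j^2\le4\gamma^2\,kd\sum_j\sum_{l\in N(j)\cap U}u_l^2\le4\gamma^2(kd)^2L^2d\le\frac1{M^2}\enspace .
\]
In particular $|M\xi_j|\le1$, so $(1+\xi_j)^M\le\ee^{M\xi_j}\le1+M\xi_j+M^2\delta_j^2$. The expected increase of $\sum_j\kappa_j^M$ is therefore at most $BM^2\sum_j\delta_j^2\le B$.
\end{proof}

\subsection{Bounding the Potential}

Each variable goes through at most $\lceil\log_2(d+1)\rceil\le d$ phases. So the number $F$ of phases started so far is always at most $nd$.

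\begin{lemma}\label{lem:inv}
After every operation of the algorithm, $w$ is feasible, $\Phi(\{i\})\le4M$ for all $i\in U$, and
\[
\Psi\le\frac{5m}\epsilon+F\le P\enspace .
\]
\end{lemma}

\begin{proof}
Initially $U=\emptyset$ and $\Psi=m(1+4/\epsilon)\le5m/\epsilon$. We check that each operation preserves the three statements.

\emph{Admitting a constraint $j$.} A marginal is changed only after all constraints containing its variable have been admitted. Hence $\pi(A_j)=\mu(A_j)$. Also $\kappa_j^M\le P$, so $\kappa_j\le1+\epsilon/8$. By~\eqref{eq:w}, the new weights have the form required in Lemma~\ref{lem:admit}, and by~\eqref{eq:lll},
\[
\rho=\Big(1+\frac\epsilon2\Big)\kappa_j\,\mu(A_j)\prod_{i\in N(j)}(1+\psi_i)\le\Big(1+\frac\epsilon2\Big)\Big(1+\frac\epsilon8\Big)(1-\epsilon)\frac{\psi_j}{1+\psi_j}\le\Big(1-\frac{3\epsilon}8\Big)\frac{\psi_j}{1+\psi_j}\enspace .
\]
So the new weights are feasible and $\Phi'(\{j\})\le3/\epsilon\le4M$. Lemma~\ref{lem:admit} also shows that the clock, the old values $\Phi(\{i\})$ and the remaining pressures do not increase. Indeed, for a neighbor of $j$ outside $U$, the numerator of the pressure grows by a factor of at most $1+\psi_j$, and the denominator by exactly this factor. Finally, the term $\kappa_j^M+4/\epsilon$ of $\Psi$ is replaced by $\Phi'(\{j\})$. Thus $\Psi$ \emph{decreases by at least $\kappa_j^M+1$}.

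\emph{A round.} If Line~\ref{ln:admit} admits $j$, let $B=\kappa_j^M+1$, using the pressure of $j$ just before it is admitted. At that moment all pressures, on or off the frontier, are at most $\max\{\kappa_j,1\}$, and neither admitting nor cooling increases them. If the frontier is empty, let $B=0$. In both cases Line~\ref{ln:admit} decreases $\Psi$ by at least $B$.

By Lemma~\ref{lem:cool} and monotonicity, cooling preserves the three statements and leaves $\|H\|\le L$. By Lemmas~\ref{lem:step} and~\ref{lem:move}, Line~\ref{ln:step} keeps the weights feasible and increases $\Psi$ by at most $B$. So the round as a whole does not increase $\Psi$. At its end, \eqref{eq:heat} and Lemma~\ref{lem:step}(b) give $\Phi(\{i\})\le\frac43(1+2M)\le4M$.

\emph{The remaining operations.} Line~\ref{ln:cara} changes no weight. Starting a phase increases $F$ by $1$ and $\Psi$ by $\sqrt{t(1-t)}\le1$. In Line~\ref{ln:round} the heavier half has mass at least $1-\theta$, so conditioning multiplies each $\pi(A_i)$, $i\in K(x)$, by at most $1/(1-\theta)$. The change in $b_i$ compensates for this. Hence no weight increases, and the three statements are preserved by monotonicity. Removing the clock only decreases $\Psi$.
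\end{proof}

\subsection{Concluding the Proof}

\paragraph{Number of probes.}
Suppose that $\theta<t<1-\theta$ still holds after $s$ rounds of a phase. By~\eqref{eq:submult} and Lemma~\ref{lem:inv}, we have $\Phi(K(x))\ge1$ and $\Phi_0\le(4M)^d$. Hence
\[
P\ge C\ge(4M)^{-d}\,\theta\,\ee^{s\gamma^2/8}\enspace .
\]
Let $\ell=\log(2nd/\epsilon)$. Then $M=O(\ell/\epsilon)$, and both $\ln(4M)$ and $\ln(P/\theta)$ are $O(\ell)$. It follows that
\[
s\le\frac8{\gamma^2}\Big(\ln\frac P\theta+d\ln(4M)\Big)=O\big(k^2d^5\epsilon^{-6}\ell^7\big)\enspace .
\]
A query admits at most $d$ constraints at the start. It then runs at most $d$ phases and admits at most one constraint per round. Each admission takes at most $3kd$ probes, so the total is $O(k^3d^7\epsilon^{-6}\ell^7)$.

\paragraph{Correctness.}
Let $i\in U$. Since $\Phi(\{i\})\ge1$, Lemma~\ref{lem:inv} gives $a_i^{-M}\le P$, so $a_i\ge1-\epsilon/16$. The factor $b_i$ is reduced at most $kd$ times, so $b_i\ge1-kd\theta=1-\epsilon/16$. Thus $(1+\epsilon/2)a_ib_i\ge1$. By~\eqref{eq:w} and feasibility,
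\[
\pi(A_i)\le w_i<1\qquad\text{at all times}\enspace .
\]
Given any sequence of queries, extend it by querying all the remaining variables. At the end every constraint has been admitted, and $\pi$ is a point mass on an assignment that agrees with all the answers. Each $\pi(A_i)$ is then $0$ or $1$, and hence $0$. So this assignment is a solution, which proves Theorem~\ref{thm:main}.\qed

\appendix

\section{Proofs for our Applications}

In each case we show that the hypothesis already implies~\eqref{eq:lll} with enough slack. We use the bound
\begin{equation}\label{eq:e}
\Big(1+\frac1r\Big)^r\le\ee\Big(1-\frac1{12r}\Big)\qquad\text{for }r\ge1\enspace,
\end{equation}
which follows from $\ln(1+z)\le z-z^2/6$ and $\ee^{-z}\le1-z/2$ for $z\in[0,1]$.

\subsection{Proof of Theorem~\ref{thm:sat}}

We repeat the calculation of~\cite{GST} and keep track of its slack. Each clause has $k$ distinct variables, and the hypothesis forces $k\ge3$. Let $G$ join the clauses that contain opposite literals. For a literal $v$, let $d_v$ be its number of occurrences and $\bar v$ its negation. Set each variable $x$ to true with probability $\frac12+\frac{2d_{\bar x}-d}{2dk}$, which can be computed with $d$ additional probes.

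Put $z=\ee/2^k$, so that $z\le 2/(d(k+1))$. Since $d_x+d_{\bar x}\le d$, every literal $v$ is false with probability at most
\[
\frac12-\frac{2d_{\bar v}-d}{2dk}=\frac12\Big(1+\frac1k\Big)\Big(1-\frac{2d_{\bar v}}{d(k+1)}\Big)\le\frac12\Big(1+\frac1k\Big)(1-z)^{d_{\bar v}}\enspace .
\]
Clause $i$ has at most $\sum_vd_{\bar v}$ neighbors, where $v$ ranges over its literals. By~\eqref{eq:e},
\[
\mu(A_i)\le\Big(1-\frac1{12k}\Big)\,z\,(1-z)^{|N(i)|}\enspace .
\]
This is~\eqref{eq:lll} with $\psi_i=z/(1-z)$ and $\epsilon=1/(12k)$, so Theorem~\ref{thm:main} applies.\qed

\subsection{Proof of Theorem~\ref{thm:sym}}

Let $G$ be the dependency graph and $\psi_i=1/\Delta$. By~\eqref{eq:e},
\[
\frac{\mu(A_i)}{\psi_i}\prod_{j\in N[i]}(1+\psi_j)\le p(\Delta+1)\Big(1+\frac1\Delta\Big)^\Delta\le1-\frac1{12\Delta}\enspace .
\]
Apply Theorem~\ref{thm:main} with $d=\Delta+1$ and $\epsilon=1/(12\Delta)$.\qed

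\subsection{Proof of Theorem~\ref{thm:hyp}}

Color the vertices uniformly at random, let $G$ be the dependency graph, and give each edge of size $r$ the weight $2\sqrt2\cdot2^{-r/2}$. The weights of the edges through any vertex then sum to at most $1/3$. For an edge $i$ of size $r$,
\[
\frac{\mu(A_i)}{\psi_i}\prod_{j\in N[i]}(1+\psi_j)\le\frac{2^{1-r}\,\ee^{r/3}}{2\sqrt2\cdot2^{-r/2}}=\frac1{\sqrt2}\Big(\frac{\ee^{1/3}}{\sqrt2}\Big)^r<\frac34\enspace .
\]
Apply Theorem~\ref{thm:main} with $\epsilon=1/4$.\qed

\end{document}
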